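\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Optimal rates in the invariance principle for maps with polynomial decay of correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We deduce the almost sure invariance principle with the optimal error $o(n^{1/p})$, for every $p>2$ and in any dimension, from decay of correlations of first and second order. No coding by independent variables is required. The main tool is a coupling inequality for martingales which is free of the $n^{1/4}$ limitation of the Skorokhod embedding. We apply the results to intermittent maps, to expanding maps and to strongly mixing sequences.
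\end{abstract}

\section{Introduction}

An estimate on the decay of correlations is often the first statistical information available about a chaotic map, and one would like to know how much it says about Birkhoff sums. Tyran-Kami\'nska \cite{TK} showed that polynomial decay implies a functional central limit theorem. This covers the intermittent maps of \cite{LSV,Young}. Here we determine how closely the sums follow a Brownian motion.

Let $(Y,\B,\nu)$ be a standard probability space and let $T:Y\to Y$ be measure preserving and ergodic. The transfer operator $\PP$ is defined by
\[
\int (\PP f)\,g\,d\nu=\int f\,(g\circ T)\,d\nu ,\qquad f\in L^1,\ g\in L^\infty .
\]
Thus $\|\PP^nf-\int f\,d\nu\|_1$ is the largest correlation between $f$ and $g\circ T^n$ with $\|g\|_\infty\le1$. Observables take values in $\R^d$, and $S_nh=\sum_{j<n}h\circ T^j$. For vectors we write $vw=\frac12(vw^\top+wv^\top)$ and $v^2=vv^\top$, so that all formulas read as they do for $d=1$. The symbol $|\cdot|$ denotes the Euclidean or the operator norm.

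For $r>1$ we say that $f\in L^r$ satisfies $(M_r)$ if
\[
\sum_{n\ge1}n^{-1-1/r}\Bigl\|\sum_{k<n}\PP^kf\Bigr\|_r<\infty .
\]
This is so if $\|\PP^nf\|_r=O(n^{-\beta})$ with $\beta>1-1/r$. Condition $(M_2)$ is due to Maxwell and Woodroofe \cite{MW}. It provides a \emph{martingale part} $\tilde h\in L^2$, with $\PP\tilde h=0$ and $\|S_n(h-\tilde h)\|_2=o(\sqrt n)$ \cite[Theorem 3]{TK}. We put $\sigma^2=\int\tilde h^2\,d\nu$.

The \emph{Functional Central Limit Theorem} (FCLT) says that $n^{-1/2}S_{[nt]}h$ converges weakly to a Brownian motion with covariance $\sigma^2$. The \emph{Almost Sure Invariance Principle} (ASIP) with rate $o(a_n)$ says that on $Y\times[0,1]$ there are independent $N(0,\sigma^2)$ variables $Z_j$ with
\[
S_nh-\sum_{j<n}Z_j=o(a_n)\qquad\text{almost everywhere.}
\]
Our two main results are as follows.

\begin{theorem}\label{t:one}
Let $p\ge2$ and let $h$ satisfy $(M_p)$. If $p>2$, assume also that $\tilde h^2-\sigma^2$ satisfies $(M_{p/2})$. Then the FCLT holds for $h$, and for $p>2$ the ASIP holds with rate $o(n^{1/p})$.
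\end{theorem}

\begin{theorem}\label{t:two}
Let $p>2$, let $h\in L^\infty$ have mean zero, and put
\[
\theta(n)=\|\PP^nh\|_1+\sup_{k\ge0}\Bigl\|\PP^n(h\,\PP^kh)-\int h\,\PP^kh\,d\nu\Bigr\|_1 .
\]
\begin{enumerate}
\item[(i)] If $\sum_n n^{p-2}\theta(n)<\infty$, the ASIP holds with rate $o(n^{1/p})$.
\item[(ii)] If $\theta(n)=O(n^{1-p})$, it holds with rate $o((n\log^sn)^{1/p})$ for every $s>1$.
\end{enumerate}
In both cases $\sigma^2=\int h^2d\nu+2\sum_{k\ge1}\int h\,(h\circ T^k)\,d\nu$.
\end{theorem}

Theorem 1 of \cite{TK} is the case $p=2$, $\|\PP^nh\|_2=O(n^{-\beta})$, $\beta>\frac12$, of Theorem \ref{t:one}. The whole case $p=2$ is known \cite{PU,MTK}; our contribution is the range $p>2$.

The rates cannot be improved. For independent variables the hypotheses of Theorem \ref{t:one} reduce to $h\in L^p$. This is necessary for the rate $o(n^{1/p})$, and we recover the polynomial rates of Koml\'os, Major and Tusn\'ady \cite{KMT,Major} and Einmahl \cite{Ein}. For every $p>2$ there is a bounded absolutely regular sequence with mixing coefficients $O(n^{1-p})$ for which the rate $o((n\log n)^{1/p})$ is impossible \cite[Theorem 2.2]{DMR14}. So in Theorem \ref{t:two} one can neither take $s=1$ nor lower the exponent $p-2$. Some second order hypothesis is also unavoidable: in Section \ref{s:pre} we give a bounded $h$ with $\PP h=0$ for which every polynomial rate fails.

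Earlier results under hypotheses of this kind stop at $p=4$. Wu \cite{Wu}, Dedecker, Doukhan and Merlev\`ede \cite{DDM}, and Cuny and Merlev\`ede \cite{CM} use the Skorokhod embedding. Under conditions of the type used in Theorem \ref{t:one} they obtain, for $p\le4$, the rate $n^{1/p}$ times a power of $\log n$. The closest predecessors of Theorem \ref{t:two} are due to Merlev\`ede and Rio \cite{MR} for $p\le3$ and to Dedecker, Merlev\`ede and Rio \cite{DMR} for $p\le4$. The latter paper assumes decay for products of up to four factors, and under the series condition in (i) it gives $o(n^{1/p}(\log n)^{1/2-1/p})$ for $p<4$, $p\ne3$. For vector observables the spectral method \cite{Gou} gives $n^{1/4+\varepsilon}$. Optimal rates for all $p$ are known in the presence of additional structure, notably for functions of independent variables \cite{BLW} and for H\"older observables on Young towers \cite{CDKM}.

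Section \ref{s:pre} reduces the problem to martingales. In Section \ref{s:main} we prove a coupling inequality (Theorem \ref{t:mart}), a martingale counterpart of Sakhanenko's inequality \cite{Sak}. From it we derive a general criterion (Theorem \ref{t:gen}) and then Theorems \ref{t:one} and \ref{t:two}. Section \ref{s:ex} contains applications, among them the optimal rate for strongly mixing sequences.

\section{Preliminaries}\label{s:pre}

We have $(\PP f)\circ T=E(f\mid T^{-1}\B)$. As in Gordin's method \cite{Gor}, put $\Pi G=G-(\PP G)\circ T$. Then $\PP\Pi G=0$ and
\begin{equation}\label{e:Pi}
\PP\bigl((\Pi G)^2\bigr)=(G-\PP G)(G+\PP G)-\bigl(G^2-\PP(G^2)\bigr).
\end{equation}
In particular $\|\Pi G\|_2^2=\int\langle G-\PP G,G+\PP G\rangle\,d\nu$.

All our decay conditions will be expressed through the functional
\[
K(f,t)=\inf\{\|f-(G-\PP G)\|_1:\ \|G\|_\infty\le t\},
\]
a variant of the $K$-functional of interpolation theory. Let $\K_r$ be the linear space of those $f\in L^1$ for which $\int_1^\infty t^{r-2}K(f,t)\,dt<\infty$.

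\begin{lemma}\label{l:MW}
If $r>1$ and $f$ satisfies $(M_r)$, then $f\in\K_r$.
\end{lemma}

\begin{proof}
We may assume that $f$ is scalar. Suppose first that $\psi=\Psi-\PP\Psi$, and put $\Psi_t=(\Psi-t)_+$. Jensen's inequality gives
\[
\Psi_t-\PP\Psi_t\le(\Psi-t)_+-(\PP\Psi-t)_+\le|\psi|1_{\{\Psi>t\}} .
\]
The left side has mean zero, so its $L^1$ norm is at most $2\int_{\Psi>t}|\psi|\,d\nu$. The same applies to $-\Psi$. Truncating $\Psi$ at $\pm t$ therefore gives $K(\psi,t)\le2\int_{|\Psi|>t}|\psi|\,d\nu$, and
\begin{equation}\label{e:atom}
\int_0^\infty t^{r-2}K(\psi,t)\,dt\le\frac2{r-1}\int|\psi||\Psi|^{r-1}d\nu .
\end{equation}

Following \cite{MW,TK}, for $\epsilon=2^{-j}$, $j\ge0$, let
\[
F_j=\epsilon\sum_{n\ge1}(1+\epsilon)^{-n-1}\sum_{k<n}\PP^kf,\qquad\text{so that}\qquad f=F_j-\PP F_j+2^{-j}F_j .
\]
Since $\sum_j2^{-j(1+1/r)}(1+2^{-j})^{-n}\le Cn^{-1-1/r}$, the numbers $a_j=2^{-j/r}\|F_j\|_r$ are summable. Put $F_{-1}=0$, $a_{-1}=0$, $b_j=a_j+a_{j-1}$, $\Psi^{(j)}=F_j-F_{j-1}$ and $\psi_j=\Psi^{(j)}-\PP\Psi^{(j)}$. Then $f=\sum\psi_j$ in $L^r$, and
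\[
\|\Psi^{(j)}\|_r\le2^{j/r}b_j,\qquad \|\psi_j\|_r\le2^{1+j/r-j}b_j .
\]
By H\"older's inequality the right side of \eqref{e:atom} for $\psi_j$ is at most $Cb_j^r$. With $b=\sum b_j$ we have $K(f,t)\le\sum_jK(\psi_j,tb_j/b)$. Hence
\[
\int_0^\infty t^{r-2}K(f,t)\,dt\le C\sum_j(b/b_j)^{r-1}b_j^r=Cb^r .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:app}
Let $p>2$ and $h\in\K_p$. There is $\tilde h\in L^2$ with $\PP\tilde h=0$ and $S_n(h-\tilde h)=o(n^{1/p})$ almost everywhere.
\end{lemma}

\begin{proof}
For $x=1,2,4,\dots$ choose $G_x$ with $\|G_x\|_\infty\le x$ such that the numbers $\epsilon_x=\|h-G_x+\PP G_x\|_1$ satisfy $\sum_xx^{p-1}\epsilon_x<\infty$. By \eqref{e:Pi},
\[
\|\Pi G_{2x}-\Pi G_x\|_2^2\le6x(\epsilon_x+\epsilon_{2x}).
\]
So $\Pi G_x$ has a limit $\tilde h$ in $L^2$, and Young's convolution inequality gives $\sum_xx^{p-2}\|\tilde h-\Pi G_x\|_2^2<\infty$.

The function $h-\tilde h$ is the sum of $\Pi G_x-\tilde h$, the coboundary $(\PP G_x)\circ T-\PP G_x$, and a remainder of $L^1$ norm $\epsilon_x$. The inequalities of Kolmogorov (in reversed time) and Markov give
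\begin{equation}\label{e:app}
\nu\Bigl(\max_{k\le n}|S_k(h-\tilde h)|>5x\Bigr)\le nx^{-2}\|\tilde h-\Pi G_x\|_2^2+nx^{-1}\epsilon_x .
\end{equation}
Fix $\eta>0$, let $n$ run through the powers of $2$, and let $x$ be the least admissible value with $x\ge\eta n^{1/p}$. The bounds \eqref{e:app} are summable, and the Borel--Cantelli lemma applies.
\end{proof}

By the central limit theorem for functions in the kernel of $\PP$ \cite[Theorem 2]{TK}, at most one $\tilde h\in L^2$ satisfies $\PP\tilde h=0$ and $n^{-1/2}S_n(h-\tilde h)\to0$ in measure. Thus $\tilde h$ is linear in $h$ and agrees with the martingale part of the Introduction.

Here is the example announced there. Let $\vartheta$ be the two-sided shift on a stationary renewal sequence $(\omega_j)$ of zeros and ones, whose gaps exceed $k$ with probability of order $1/(k\log^2k)$. Put
\[
T(\omega,y)=(\vartheta\omega,\,2y\bmod1),\qquad h(\omega,y)=\omega_0\,\mathrm{sgn}(y-\tfrac12).
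\]
Then $T$ is ergodic, $\PP h=0$ and $\sigma^2>0$. By the Borel--Cantelli lemma, almost surely $S_kh$ is constant on $[n,n+n/\log^3n]$ for infinitely many $n$. A Gaussian random walk moves by less than $n^{1/p}$ on this interval with probability at most $\exp(-cn^{1-2/p}/\log^3n)$, which is summable. So the rate $o(n^{1/p})$ fails for every $p>2$.

Finally we fix some probabilistic conventions. The $\sigma$-algebras of a filtration $(\F_k)$ are generated by random elements of Polish spaces, and $E_k=E(\cdot\mid\F_k)$. Our couplings are built from regular conditional distributions. They can therefore be carried out conditionally, and realised with one additional independent uniform variable \cite[Theorem 6.10]{Kal}. A \emph{Gaussian walk} has independent $N(0,\Id)$ increments. For martingale differences $\xi_i$ and $q\ge2$ we use Burkholder's inequality \cite[Theorem 21.1]{Bur}:
\begin{equation}\label{e:Bur}
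E\max_k\Bigl|\sum_{i\le k}\xi_i\Bigr|^q\le C_qE\Bigl(\sum_iE_{i-1}|\xi_i|^2\Bigr)^{q/2}+C_q\sum_iE|\xi_i|^q .
\end{equation}
The right side is at most $2C_q(\sum\|\xi_i\|_q^2)^{q/2}$.

\section{The main results}\label{s:main}

Let $g\ge1$. A martingale $M_k=D_1+\dots+D_k$, $0\le k\le n$, in $\R^d$ is called \emph{$g$-regular} if
\begin{enumerate}
\item[(R1)] the conditional law of each $D_k$ given $\F_{k-1}$ is, almost surely, either carried by $\{|v|\le g\}$ or Gaussian with covariance at most $g^2\Id$;
\item[(R2)] $|E_s(M_t-M_s)^2-(t-s)\Id|\le g^2$ for all $s<t$.
\end{enumerate}

\begin{lemma}\label{l:core}
For every $r\ge1$ there is $C=C(r,d)$ with the following property. If $M$ is $g$-regular and $n\le Rg^2$, where $R\ge2$, then there is a Gaussian walk $W$, independent of $\F_0$, such that
\[
\Prob\Bigl(\max_{k\le n}|M_k-W_k|>CgR^{1/r}\Bigm|\F_0\Bigr)\le CR^{-r}.
\]
\end{lemma}

The proof combines the dyadic scheme of \cite{KMT} with conditional quantile transforms as in \cite{MR}. Conditioning on exact future values would call for a local limit theorem, which is not available. Instead we observe the future through Gaussian noise, and in such an order that the past is always known exactly. Brownian embedding \cite{EMZ} and the completion of a random variance by independent Gaussian noise \cite{Bol} are familiar from the central limit theorem. Noise on a dyadic tree also appears, for another purpose, in \cite{DNPR}.

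\begin{proof}
We condition on $\F_0$ and may assume that $R$ is large. Put $\lambda=R^{1/(20r)}$ and $w=\lceil g^2\lambda^{20}\rceil$. Let $J\ge0$ be minimal with $2^Jw\ge n$; then $2^J\le R$. Appending independent $N(0,\Id)$ steps, we may assume that $n=2^Jw$. Multiples of $w$ are called \emph{grid points}. An event is \emph{negligible} if its probability is $O(R^{-q})$ for every $q$. A union of $O(R^2)$ such events is negligible, and any fixed power of $J+1$ is smaller than $\lambda^{1/2}$.

\smallskip
\emph{Step 1: a continuous martingale with a regular bracket.} Realise the $k$th generator of the filtration as a function of the previous ones and of the increment over $[k-1,k]$ of an auxiliary Brownian motion, whose filtration is $(\G_t)$. Then $M_t=E(M_n\mid\G_t)$ is a continuous extension of $M$. Put $e_t=\langle M\rangle_t-t\,\Id$.

Let $v_k=E_{k-1}|D_k|^2$. By (R2), $E_j\sum_{j<k\le t}v_k\le d(t-j+g^2)$. Expanding the power and conditioning repeatedly, we get
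\[
E\Bigl(\sum_{s<k\le t}v_k\Bigr)^q\le q!\,d^q(t-s+g^2)^q .
\]
By (R1), $E_{k-1}|D_k|^q\le C_qg^{q-2}v_k$. So \eqref{e:Bur} and Doob's inequality give, for integers $s<t$,
\begin{equation}\label{e:osc}
\Bigl\|\sup_{s\le u\le t}|M_u-M_s|\Bigr\|_q\le C_q(\sqrt{t-s}+g).
\end{equation}
By the Burkholder--Davis--Gundy inequality, the oscillation of $e$ over a block of at most $\lceil g^2\rceil$ steps has $L^q$ norm at most $C_qg^2$. By (R2), $e_k$ is within $g^2$ of the martingale $E(e_n\mid\G_k)$ at integer times. Cutting $(s,t]$ into such blocks and using \eqref{e:Bur}, we obtain
\[
\Bigl\|\sup_{s\le u\le t}|e_u-e_s|\Bigr\|_q\le C_qg\sqrt{t-s}\qquad(t-s\ge g^2).
\]

Stop $M$ at the first time $u$ at which $|e_u-e_s|\ge g\lambda\sqrt{u-s+w}$ for some grid point $s\le u$. Continue from there with the increments of an independent standard Brownian motion, enlarging $(\G_t)$ accordingly. The resulting continuous martingale $X$ equals $M$ outside a negligible event. For grid points $s<t$ it always satisfies
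\begin{equation}\label{e:br}
|\langle X\rangle_t-\langle X\rangle_s-(t-s)\Id|\le2g\lambda\sqrt{t-s},
\end{equation}
and consequently $\|X_t-X_s\|_q\le C_q\sqrt{t-s}$.

\smallskip
\emph{Step 2: observations.} Put $c=1/(J+1)$. For each dyadic subinterval $I=(a,b]$ of $(0,n]$ of length at least $w$ let
\[
O_I=X_b+\sqrt{c|I|}\,\xi_I\quad\text{if }|I|>w,\qquad O_I=X_b\quad\text{if }|I|=w,
\]
where the $\xi_I$ are independent $N(0,\Id)$ variables, independent of $\G_n$. List the scalar coordinates of all the $O_I$ by increasing $a$, then by decreasing $|I|$, then by coordinate. Call this list $O$.

Let $O^*$ be the same list with a standard Brownian motion $B$ in place of $X$. Subtract from each entry $o$ of $O^*$ its conditional expectation given the earlier entries. This produces independent Gaussian innovations, of variances $s_o^2$, which form a vector $AO^*$. The matrix $A$ is deterministic and invertible. Put $\iota=AO$.

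Fix an entry $o$ belonging to $I=(a,b]$. Each earlier entry belongs either to a subinterval of $(0,a]$ or to an interval containing $I$, and the former entries determine $X_a$. Let $y=(y_0,y')$ consist of $o$ and of the earlier entries of the latter kind, each with the corresponding coordinate of $X_a$ subtracted. By the Markov property of $B$,
\[
\iota_o=y_0-L(y'),
\]
where $L$ is the linear regression function of the Brownian model.

We shall construct independent variables $Z_o\sim N(0,s_o^2)$ such that, outside a negligible event,
\begin{equation}\label{e:inn}
|\iota_o-Z_o|\le Cg\lambda^{11}\qquad\text{for all }o.
\end{equation}

If $|I|=w$, let $Z_o$ be independent of everything else. The function $L$ involves one coordinate of each $I'\supsetneq I$, and in the Brownian model $L(y')$ has variance at most $w$. So the coefficient belonging to $I'$ is at most $(w/c|I'|)^{1/2}$ in absolute value. Therefore $\|\iota_o\|_q\le C_q(J+1)^{3/2}\sqrt w$, and \eqref{e:inn} follows for these entries.

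If $|I|>w$, let $\mathcal H_o$ be generated by $\G_a$, by the $\xi_{I'}$ with $I'\subset(0,a]$, and by $y'$. These $\sigma$-algebras increase along the list, and all entries before $o$ are $\mathcal H_o$-measurable. Let $F_o$ be the conditional distribution function of $\iota_o$ given $\mathcal H_o$; it is continuous. With $\Phi$ the standard normal distribution function, put
\[
Z_o=s_o\Phi^{-1}(F_o(\iota_o)).
\]
Then $Z_o$ is $N(0,s_o^2)$ and independent of $\mathcal H_o$. Hence all the $Z_o$ are independent.

\smallskip
\emph{Step 3: proof of \eqref{e:inn} for $|I|>w$.} The vector $y$ has at most $d(J+1)$ entries. It is the sum of a vector $\mathbf X$, made of coordinates of increments $X_{b'}-X_a$, and of independent Gaussian noise with a diagonal covariance matrix $V$. Let $\hat\Gamma$ be the random matrix of mutual brackets of the entries of $\mathbf X$, and let $\Gamma$ be its value in the Brownian model. Put $\Lambda=\Gamma+V$ and $\hat V=\Lambda-\hat\Gamma$.

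By \eqref{e:br}, every entry of $V^{-1/2}(\hat V-V)V^{-1/2}$ is at most $2g\lambda/(c\sqrt{|I|})$ in absolute value. So the norm of this matrix is at most
\[
\delta:=g\lambda^2/\sqrt{|I|},\qquad\text{and}\qquad R^{-1/2}\le\delta\le\lambda^{-8}.
\]
Since the brackets are bounded, the exponential martingale identity gives
\[
E\bigl(\exp(i\langle z,\mathbf X\rangle+\tfrac12\langle z,\hat\Gamma z\rangle)\mid\G_a\bigr)=1 .
\]
Multiply by $\exp(-\frac12\langle z,\Lambda z\rangle)$ and invert the Fourier transform. Write $\varphi_V$ for the $N(0,V)$ density and $f$ for the conditional density of $y$ given $\G_a$. We find
\begin{equation}\label{e:dens}
\varphi_\Lambda(y)=E\bigl(\varphi_{\hat V}(y-\mathbf X)\mid\G_a\bigr),\qquad\text{while}\qquad f(y)=E\bigl(\varphi_V(y-\mathbf X)\mid\G_a\bigr).
\end{equation}

If $|V^{-1/2}z|\le\lambda^2$, then $|\log\varphi_V(z)-\log\varphi_{\hat V}(z)|\le C\delta\lambda^4$. For any $z$, both densities are at most $2\varphi_V(0)\exp(-|V^{-1/2}z|^2/4)$. Thus for all $z$
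\begin{equation}\label{e:cmp}
|\varphi_V(z)-\varphi_{\hat V}(z)|\le C\delta\lambda^4\varphi_{\hat V}(z)+4\varphi_V(0)e^{-\lambda^4/8}e^{-|V^{-1/2}z|^2/8}.
\end{equation}

Let $V_1$ and $\Lambda_1$ be the blocks corresponding to $y'$. Outside a negligible event, $|V_1^{-1/2}y'|\le\lambda$. Since $V_1\le\Lambda_1\le(1+d(J+1)^2)V_1$, we then have $\varphi_{\Lambda_1}(y')\ge e^{-\lambda^2}\varphi_{V_1}(0)$. Insert \eqref{e:cmp} into \eqref{e:dens}, integrate in $y_0$ over a Borel set $E\subset\R$, and divide by $\varphi_{\Lambda_1}(y')$. With $\mu=N(L(y'),s_o^2)$ this gives
\[
\Bigl|\frac{\int_Ef(y_0,y')\,dy_0}{\varphi_{\Lambda_1}(y')}-\mu(E)\Bigr|\le C\delta\lambda^4\mu(E)+e^{-\lambda^3}.
\]
Normalising with $E=\R$, we obtain, uniformly in $z\in\R$,
\[
F_o(s_oz)=\Phi(z)\bigl(1+O(\delta\lambda^4)\bigr)+O(e^{-\lambda^3}),
\]
and the same estimate for the upper tails.

Outside a negligible event $|Z_o|\le\lambda s_o$; by symmetry let $Z_o\le0$. Then $\Phi(Z_o/s_o)\ge e^{-\lambda^2}$. Since $\delta\ge R^{-1/2}$, the additive error is absorbed, and
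\[
\Phi(\iota_o/s_o)=\Phi(Z_o/s_o)\bigl(1+O(\delta\lambda^4)\bigr).
\]
The derivative of $\log\Phi$ is bounded below on $(-\infty,1]$, and $s_o^2\le2|I|$. Hence $|\iota_o-Z_o|\le C\delta\lambda^4s_o\le Cg\lambda^6$, which proves \eqref{e:inn}.

\smallskip
\emph{Step 4: reconstruction.} The matrix $A$ does not mix coordinates, so we use scalar notation. For a grid point $t>0$, the value $X_t$ is an entry of $O=A^{-1}\iota$, say $X_t=\sum_I\gamma_I(t)\iota_I$. Define $W_t=\sum_I\gamma_I(t)Z_I$. Since $(Z_I)$ has the law of $AO^*$, the process $W$ is a Brownian motion on the grid. We claim that
\begin{equation}\label{e:gain}
\sum_I|\gamma_I(t)|\le\lambda .
\end{equation}

Fix $I=(a,b]$, and in the Brownian model condition on the entries preceding it. Then $\gamma_I(t)=\mathrm{Cov}(B_t,B_b)/s_I^2$ and $s_I^2\ge\mathrm{Var}(B_b)$. So $|\gamma_I(t)|\le|\beta(t)|$, where $\beta(t)$ is the slope of the regression of $B_t$ on $B_b$. Clearly $\beta(t)=0$ for $t\le a$ and $\beta(t)=(t-a)/(b-a)$ on $I$.

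Let $I=I_0\subset I_1\subset\cdots$ be the dyadic ancestors of $I$, with right endpoints $b_i$. If $I_{i-1}$ is the right half of $I_i$, then $b_i=b_{i-1}$. Otherwise $b_i-b_{i-1}=|I_i|/2$. In that case the observations at times $\ge b_i$ amount to a Gaussian likelihood for $B_{b_i}$ with precision at least $1/(c|I_i|)$. By the Markov property,
\[
0\le\beta(b_i)\le\frac{c|I_i|}{c|I_i|+|I_i|/2}\,\beta(b_{i-1})\le2c\,\beta(b_{i-1}).
\]
Between the $b_i$ the function $\beta$ is linear, so it is nonincreasing after $b$.

At most $J+1$ intervals have $a<t<b$. Every other interval with $\gamma_I(t)\ne0$ lies in one of the at most $J+1$ maximal dyadic subintervals of $(0,t]$. If it is reached from there by $k$ halvings, $z$ of which select the left half, then $|\gamma_I(t)|\le(2c)^z$. For fixed $k\le J$ these bounds add up to $(1+2c)^k\le e^2$. The sum in \eqref{e:gain} is therefore at most $(J+1)+e^2(J+1)^2\le\lambda$.

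By \eqref{e:inn} and \eqref{e:gain}, $|X_t-W_t|\le Cg\lambda^{12}$ on the grid, outside a negligible event. Fill in $W$ by independent Brownian bridges. By \eqref{e:osc}, outside a negligible event neither $M$ nor $W$ moves by more than $\lambda\sqrt w\le2g\lambda^{11}$ between neighbouring grid points. Since $\lambda^{12}\le R^{1/r}$, the lemma follows.
\end{proof}

A single application of Lemma \ref{l:core} loses a small power of $n$. The next theorem removes this loss and allows (R1) and (R2) to fail occasionally.

\begin{theorem}\label{t:mart}
Let $r\ge2$ be an integer, let $x\ge1$ be a power of $2$, and let $M_k=D_1+\dots+D_k$, $k\le n$, be a square integrable martingale in $\R^d$. For each $g\in\{x,x/2,\dots,1\}$ let $D_k^g$ be martingale differences and $H_k^g$ adapted symmetric matrices, with $|D_k^g|\le g$ and $|H_k^g|\le g^2$. Define $\rho_k^g$ and $\kappa_g$ by
\begin{gather}
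E_{k-1}(D_k^g)^2-\Id=H_{k-1}^g-E_{k-1}H_k^g+\rho_k^g,\label{e:rho}\\
\kappa_g=\sum_{k\le n}E\bigl(|D_k-D_k^g|^2+|\rho_k^g|\bigr).\notag
\end{gather}
Then there is a Gaussian walk $W$, independent of $\F_0$, such that with $C=C(r,d)$
\[
\Prob\Bigl(\max_{k\le n}|M_k-W_k|>C(x+n^{1/r})\Bigr)\le Cn^{-r}+Cx^{-r}\sum_gg^{r-2}\kappa_g .
\]
\end{theorem}

\begin{proof}
We pass from $M$ to a $3$-regular martingale through a chain $M^x,M^{x/2},\dots,M^1$. Put $D^{2x}=D$ and $\kappa_{2x}=0$, and at level $g$ let
\[
u=x/g,\qquad \ell=\ell_g=6x^2u^{2r},\qquad A_k^g=|\rho_k^g|+E_{k-1}|D_k^{2g}-D_k^g|^2,
\]
\[
\omega_g=g^{-2}\sum_kEA_k^g\le2g^{-2}(\kappa_g+\kappa_{2g}).
\]

\emph{Step 1: free steps and episodes.} All steps are called free at level $2x$. At level $g$ start from $s=0$. Declare the steps $k=s+1,s+2,\dots$ \emph{free} as long as $k$ is free at level $2g$ and $\sum_{s<i\le k}A_i^g\le g^2$. Suppose that the rule first fails at $k=\tau+1$, where $\tau=s$ is allowed. Then $(\tau,\tau']$, with $\tau'=\min(\tau+\ell,n)$, is called an \emph{episode}, and we start again from $s=\tau'$. The set of free steps is $(\F_k)$-predictable.

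Let $N_g$ be the number of episodes. Since $\ell_g\ge\ell_{2g}$, each episode of level $2g$ causes at most one failure of the rule. Every other failure uses up more than $g^2$ of the sum $\sum_kA_k^g$. Hence
\begin{equation}\label{e:N}
EN_g\le\sum_{g'\ge g}\omega_{g'}.
\end{equation}
To an episode preceded by the free stretch $(s,\tau]$ we attach the matrix
\[
\Delta=H_s^g-H_\tau^g+\sum_{s<i\le\tau}\rho_i^g,\qquad|\Delta|\le3g^2\le\ell/2 .
\]

\emph{Step 2: the processes $M^g$.} The $k$th increment of $M^g$ will be $D_k^g$ if $k$ is free, and $(\Id-\Delta/\ell)^{1/2}\zeta_k$ if $k$ lies in an episode. We shall choose the $\zeta_k$ and a filtration $(\F_k^g)$, with $\F_0^g=\F_0$, so that:
\begin{enumerate}
\item[(a)] $M^g$ is adapted and the set of free steps is predictable;
\item[(b)] on the event that $k$ is free, $E(\xi\mid\F_i^g)=E_i\xi$ for $i=k-1,k$ and all integrable $\F_n$-measurable $\xi$;
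\item[(c)] on the event that $k$ is in an episode, $\Delta$ is $\F_{k-1}^g$-measurable and the conditional law of $\zeta_k$ given $\F_{k-1}^g$ is $N(0,\Id)$.
\end{enumerate}

These properties make $M^g$ a $3g$-regular martingale. Indeed, (R1) is clear. For (R2) let
\[
Q_k=H_s^g-H_k^g+\sum_{s<i\le k}\rho_i^g
\]
on a free stretch $(s,\tau]$, and $Q_k=(1-(k-\tau)/\ell)\Delta$ on the following episode. Then $|Q_k|\le3g^2$. By \eqref{e:rho}, the conditional covariance of the $k$th increment of $M^g$ is
\[
\Id+Q_k-Q_{k-1}+1_{\{k\text{ free}\}}(H_k^g-E_{k-1}H_k^g).
\]
By (a) and (b) the last term is a martingale difference. So (R2) holds with the bound $6g^2$.

At level $x$ take the $\zeta_k$ independent of everything and $\F_k^x=\F_k\vee\sigma(\zeta_1,\dots,\zeta_k)$. If there is no episode, then $M_k-M_k^x=\sum_{i\le k}(D_i-D_i^x)$. By \eqref{e:N} and Kolmogorov's inequality,
\begin{equation}\label{e:top}
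\Prob\bigl(\max_k|M_k-M_k^x|>x\bigr)\le2\omega_x .
\end{equation}

\emph{Step 3: from level $2g$ to level $g$.} Let $\eta_k$ be new independent uniform variables, and $\mathcal E_k=\F_k^{2g}\vee\sigma(\eta_1,\dots,\eta_k)$. The martingale $M^{2g}$ is $6g$-regular for $(\mathcal E_k)$. By (a) and (b) at level $2g$, the endpoints $\tau,\tau'$ of each episode of level $g$ are stopping times for $(\mathcal E_k)$, and $\Delta$ is $\mathcal E_\tau$-measurable.

We treat the episodes in turn. In each of them we choose $(\zeta_k)_{\tau<k\le\tau'}$, with the help of $\eta_{\tau'}$, to be standard Gaussian, $\mathcal E_{\tau'}$-measurable and independent of $\mathcal E_\tau$. We then put
\[
\F_k^g=\mathcal E_\tau\vee\sigma(\zeta_{\tau+1},\dots,\zeta_k)\quad\text{for }\tau<k<\tau',
\]
and $\F_k^g=\mathcal E_k$ at all other times. Any such choice satisfies (a)--(c).

Let $\delta_k=M_k^{2g}-M_k^g$ and $y=C_1g\sqrt u$, where $C_1\ge1$ is a large constant. If $|\delta_\tau|>2y$, choose the $\zeta_k$ independently of everything. Otherwise we claim that they can be chosen so that
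\begin{equation}\label{e:epi}
|\delta_{\tau+k}-(1-k/\ell)\delta_\tau|\le y\qquad(0\le k\le\tau'-\tau)
\end{equation}
with conditional probability at least $1-Cu^{-r}$.

Apply Lemma \ref{l:core} to $M_{\tau+k}^{2g}-M_\tau^{2g}$, with $R=u^{2r+2}$ and exponent $4r+4$. It gives a Gaussian walk $W'$, independent of $\mathcal E_\tau$, which stays within $y/2$ of this process except with probability $Cu^{-r}$. The law of $(W'_k+k\delta_\tau/\ell)_{k\le\ell}$ is within $|\delta_\tau|/\sqrt\ell\le Cu^{-r}$ of the law of a Gaussian walk in total variation. So, except with probability $Cu^{-r}$, this process coincides with a Gaussian walk $W''$ independent of $\mathcal E_\tau$. Let the $\zeta_k$ be the increments of $W''$. Finally $|(\Id-\Delta/\ell)^{1/2}-\Id|\le3g^2/\ell$, and
\[
\Prob\Bigl(\frac{3g^2}{\ell}\max_{k\le\ell}|W''_k|>\frac y2\Bigr)\le\frac{Cg^4}{\ell y^2}\le Cu^{-r}.
\]
This proves \eqref{e:epi}.

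On a free stretch the increments of $\delta$ are the $(\F_k)$-martingale differences $D_k^{2g}-D_k^g$. They are bounded by $3g$, and their conditional second moments have a sum $\Sigma\le g^2$. By \eqref{e:Bur} with $q=2r+2$, the probability that $\delta$ moves by more than $y$ on the stretch is at most $Cy^{-q}g^{q-2}E\Sigma\le Cu^{-r}g^{-2}E\Sigma$. Summed over all stretches this gives $Cu^{-r}\omega_g$.

Suppose that none of these exceptional events occurs. By induction, $|\delta|\le2y$ at the start of each episode, $|\delta|\le3y$ during it, and $|\delta|\le y$ at its end if it has full length. Therefore
\begin{equation}\label{e:lev}
\Prob\bigl(\max_k|M_k^{2g}-M_k^g|>3C_1xu^{-1/2}\bigr)\le Cu^{-r}(EN_g+\omega_g).
\end{equation}

\emph{Step 4: summation.} The errors in \eqref{e:top} and \eqref{e:lev} add up to at most $Cx$. By \eqref{e:N}, the probabilities add up to at most
\[
C\sum_g(g/x)^r\omega_g\le Cx^{-r}\sum_gg^{r-2}\kappa_g .
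\]
It remains to apply Lemma \ref{l:core} to the $3$-regular martingale $M^1$, with $R=\max(n,2)$.
\end{proof}

We return to the map $T$. For $h\in\K_p$ put
\[
\kappa(\tilde h,t)=\inf\bigl\{\|\tilde h-m\|_2^2+K\bigl(\PP(m^2)-\sigma^2,\,t^2\bigr):\ \PP m=0,\ \|m\|_\infty\le t\bigr\}.
\]

\begin{theorem}\label{t:gen}
Let $p>2$. If $h\in\K_p$ and $\int_1^\infty t^{p-3}\kappa(\tilde h,t)\,dt<\infty$, then the ASIP holds for $h$ with rate $o(n^{1/p})$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:app} it suffices to treat $\tilde h$, and we may assume that $\sigma^2\ne0$. The function $\tilde h$ takes its values in the range of $\sigma^2$. After a linear change of variables on that range, which preserves the hypothesis, we have $\sigma^2=\Id$.

Fix an integer $r>p$ and let $n=2^k$. We apply Theorem \ref{t:mart} to the block $[n,2n)$ in reversed time:
\[
\F_i=T^{-(2n-i)}\B,\quad D_i=\tilde h\circ T^{2n-i},\quad D_i^g=m_g\circ T^{2n-i},\quad H_i^g=H_g\circ T^{2n-i}.
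\]
Here $m_g$ is nearly optimal for $\kappa(\tilde h,g)$, and $H_g$ is symmetric and nearly optimal for $K(\PP(m_g^2)-\Id,g^2)$. Then $\kappa_g$ is arbitrarily close to $n\kappa(\tilde h,g)$. Reversing the order of summation at most doubles the maximal error. We obtain independent $N(0,\Id)$ variables $Z_j$, $n\le j<2n$, such that
\begin{multline}\label{e:block}
\Prob\Bigl(\max_{l\le n}\Bigl|\sum_{n\le j<n+l}(\tilde h\circ T^j-Z_j)\Bigr|>C(x+n^{1/r})\Bigr)\\
\le Cn^{-r}+Cnx^{-r}\sum_{g\le x}g^{r-2}\kappa(\tilde h,g).
\end{multline}

These $Z_j$ are functions of $T^ny$ and of an auxiliary uniform variable reserved for this block, and they are independent of $T^{2n}y$. All later blocks are functions of $T^{2n}y$ and of their own auxiliary variables. So the Gaussian variables of different blocks are independent. We add an independent $Z_0$.

Let $x\ge1$ be the least power of $2$ with $x\ge\eta n^{1/p}$. For fixed $\eta>0$ the bounds \eqref{e:block} are summable in $k$, because, with $x$ and $g$ running through powers of $2$,
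\[
\sum_xx^{p-r}\sum_{g\le x}g^{r-2}\kappa(\tilde h,g)\le C\sum_gg^{p-2}\kappa(\tilde h,g)<\infty .
\]
They remain summable if $\eta=\eta_k$ tends to $0$ slowly enough. By the Borel--Cantelli lemma the error in the $k$th block is then $o(2^{k/p})$ almost everywhere. Summing over the blocks completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
The FCLT is \cite[Theorem 1]{MTK}. (For $d>1$ that theorem gives tightness of each coordinate, and the finite-dimensional limits come from $S_n\tilde h$.)

Let $p>2$. By Lemma \ref{l:MW}, $h\in\K_p$ and $\tilde h^2-\sigma^2\in\K_{p/2}$. The hypothesis also includes $\tilde h\in L^p$. Put
\[
m=\Pi\bigl(\tilde h1_{\{|\tilde h|\le t/2\}}\bigr),\qquad h'=\tilde h1_{\{|\tilde h|>t/2\}}.
\]
Then $\|m\|_\infty\le t$, $\tilde h-m=\Pi h'$ and $\PP(\tilde h^2)-\PP(m^2)=\PP(h'^2)+(\PP h')^2$. Since $K(\PP f,t)\le K(f,t)$, we get
\[
\kappa(\tilde h,t)\le K(\tilde h^2-\sigma^2,t^2)+3\int_{|\tilde h|>t/2}|\tilde h|^2d\nu .
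\]
Both terms are integrable against $t^{p-3}dt$ on $[1,\infty)$, so Theorem \ref{t:gen} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Assume $\|h\|_\infty\le1$. The sequence $\theta$ is nonincreasing. Put $\Theta(n)=\sum_{k\ge n}\theta(k)$ and $G_n=\sum_{k<n}\PP^kh$. Since $G_n-\PP G_n=h-\PP^nh$, we have $K(h,n)\le\theta(n)$. So Lemma \ref{l:app} applies with these $G_n$; in case (ii) we use any exponent in $(2,p)$.

For $n'>n$ the function $F=G_{n'}-G_n$ has $\|F-\PP F\|_\infty\le2$ and $\|F+\PP F\|_1\le2\Theta(n)$. By \eqref{e:Pi}, $m=\Pi G_n$ therefore satisfies
\[
\|\tilde h-m\|_2^2\le4\Theta(n),\qquad \|m\|_\infty\le2n .
\]
Write $h(G_n+\PP G_n)=\sigma_n^2+\phi$, where $\sigma_n^2$ is constant and $\int\phi\,d\nu=0$. The function $\phi$ is a sum of $2n$ centred terms $h\,\PP^kh$. Hence $\|\phi\|_\infty\le4n$ and $\|\PP^n\phi\|_1\le2n\theta(n)$. Put $H=\sum_{i<n}\PP^i\phi-G_n^2$, so that $\|H\|_\infty\le5n^2$. By \eqref{e:Pi},
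\[
\PP(m^2)-\sigma_n^2-(H-\PP H)=\PP^n\phi-(\PP^nh)(G_n+\PP G_n),
\]
and the right side has $L^1$ norm at most $4n\theta(n)$. Integrating and letting $n\to\infty$ shows that $\sigma^2=\lim\sigma_n^2$. This is the stated series, and $|\sigma^2-\sigma_n^2|\le2\Theta(n)$. Altogether,
\begin{equation}\label{e:bdd}
K(h,n)\le\theta(n),\qquad\kappa(\tilde h,3n)\le6\Theta(n)+4n\theta(n).
\end{equation}

Since $\sum n^{p-3}\Theta(n)\le C\sum n^{p-2}\theta(n)$, part (i) follows from Theorem \ref{t:gen}. In case (ii) the right sides of \eqref{e:app} and \eqref{e:block} are $O(n^{-r}+nx^{-p})$. For $n=2^k$ take $x$ of order $(nk^{s'})^{1/p}$ with $1<s'<s$. The bounds are summable, and we conclude as before.
\end{proof}

\section{Some examples}\label{s:ex}

\subsection{Maps with a neutral fixed point}

For $0<\gamma<\frac12$ consider the map of \cite{LSV},
\[
T_\gamma(y)=\begin{cases}y(1+2^\gamma y^\gamma),&0\le y\le\frac12,\\ 2y-1,&\frac12<y\le1,\end{cases}
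\]
with its absolutely continuous invariant probability measure. If the coordinates of $h$ have bounded variation and mean zero, then $\theta(n)=O(n^{1-1/\gamma})$; see \cite[Proposition 1.17]{DGM} and \cite[Section 4.2]{DMR}. Theorem \ref{t:two}(ii) gives the ASIP with rate
\[
o\bigl(n^\gamma(\log n)^{\gamma+\varepsilon}\bigr)\qquad\text{for every }\varepsilon>0 .
\]
For H\"older observables this rate was obtained, and shown to be optimal, in \cite{CDKM}. For scalar observables of bounded variation the best earlier rate we know is $n^{\max(\gamma,1/4)}$ times a power of $\log n$ greater than $\frac12$ \cite{DMR}.

\subsection{Unbounded observables of expanding maps}

Suppose that $G=\sum_{n\ge0}\PP^nh$ converges in $L^p$. Then $\tilde h=\Pi G$, and \eqref{e:Pi} gives
\[
\tilde h^2=h(G+\PP G)+F-\PP F,\qquad F=\tilde h^2-G^2\in L^{p/2}.
\]
The second hypothesis of Theorem \ref{t:one} is then equivalent to $(M_{p/2})$ for the explicit function $h(G+\PP G)-\sigma^2$.

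Let $T$ be a uniformly expanding interval map in the sense of \cite[Definition 3.1]{CM}, for instance the Gauss map or a $\beta$-transformation. Let $h\in L^p$ have mean zero and finitely many intervals of monotonicity. The $\phi$-dependence coefficients of these maps decay exponentially, so \cite[Lemma 4.3]{CM} gives, for some $\varrho<1$,
\[
\|\PP^nh\|_p+\sup_k\Bigl\|\PP^n(h\,\PP^kh)-\int h\,\PP^kh\,d\nu\Bigr\|_{p/2}\le C\varrho^n .
\]
The term with indices $n,k$ is also at most $C\varrho^k$ by H\"older's inequality, so these terms are summable over both indices. Theorem \ref{t:one} yields the rate $o(n^{1/p})$ for every $p>2$. Theorem 3.4 of \cite{CM} covers $p\le4$, with additional logarithmic factors.

\subsection{Strongly mixing sequences}

Let $(X_j)_{j\ge0}$ be a strictly stationary centred sequence in $\R^d$ with strong mixing coefficients $\alpha(n)$. Let $Q(v)=\inf\{t\ge0:\Prob(|X_0|>t)\le v\}$.

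\begin{corollary}
If $p>2$, $E|X_0|^p<\infty$ and
\[
\sum_{n\ge1}n^{p-2}\int_0^{\alpha(n)}Q^p(v)\,dv<\infty,
\]
then the ASIP holds for $(X_j)$ with rate $o(n^{1/p})$.
\end{corollary}

Under this condition Merlev\`ede and Rio \cite{MR} obtained $O(n^{1/p}(\log n)^{1/2-1/p})$ for $d=1$ and $p<3$. We use Rio's truncation and his covariance inequality $|\mathrm{Cov}(\xi,\eta)|\le4\int_0^\alpha Q_{|\xi|}Q_{|\eta|}$; see \cite{Rio}.

\begin{proof}
Let $T$ be the shift and $h=X_0\not\equiv0$. Enlarging $\alpha$ slightly, we may assume that it is positive. Put $a(v)=\min\{n\ge1:\alpha(n)\le v\}$ and $R=aQ$. The hypothesis gives $\int_0^1R^{p-1}Q<\infty$. For large $t$ let
\[
u=\inf\{v:R(v)\le t\},\qquad n=a(u),\qquad b=Q(u).
\]
Then $nb\le t$ and $\alpha(n)\le u$, and $v<u$ exactly when $R(v)>t$.

Let $f$ be the centred version of $h1_{\{|h|\le b\}}$. The coefficients $\theta(k)$ of $f/(2b)$ are at most $C\alpha(k)$. By \eqref{e:bdd},
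\begin{gather*}
K(h,2t)\le\|h-f\|_1+Cbu\le C\int_0^uQ,\\
\kappa(\tilde f,6t)\le Cb^2\int_0^ua\le C\int_0^uRQ .
\end{gather*}
By Fubini's theorem the first bound gives $h\in\K_p$.

The quantile function of $|h|1_{\{|h|>b\}}$ is at most $Q1_{[0,u)}$. So the covariance inequality bounds by $C\int_0^uRQ$ both $\sup_k k^{-1}\|S_k(h-f)\|_2^2$ and the difference between the covariance series of $h$ and $f$. The central limit theorem for $h-f$ and Fatou's lemma give the same bound for $\|\tilde h-\tilde f\|_2^2$. Letting $t\to\infty$ shows that $\int\tilde h^2d\nu$ is the covariance series of $h$. Consequently
\[
\kappa(\tilde h,6t)\le2\kappa(\tilde f,6t)+2\|\tilde h-\tilde f\|_2^2+\Bigl|\int(\tilde h^2-\tilde f^2)\,d\nu\Bigr|\le C\int_0^uRQ .
\]
The integral of the right side against $t^{p-3}dt$ is at most $C\int_0^1R^{p-1}Q$, and Theorem \ref{t:gen} applies.
\end{proof}

\section{Conclusions}

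Decay of correlations of first and second order gives the same polynomial rates in the invariance principle as independence does. This holds for all $p>2$, in every dimension, and without a logarithmic loss. The examples show that the hypotheses can be read off from known estimates on the transfer operator or on mixing coefficients. Our method does not settle the exponential case: if $\theta(n)$ decays exponentially, Theorem \ref{t:two} gives $o(n^\varepsilon)$ for every $\varepsilon>0$, and we do not know whether the error can always be reduced to a multiple of $\log n$.

\end{document}
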